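\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\pp}{\mathbb{P}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\oo}{\mathcal{O}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Bs}{Bs}

\newtheorem{introthm}{Theorem}
\newtheorem{introcor}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title{The index of toroidalization for klt singularities}
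\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Moraga proved that a finite group acting on an $n$-dimensional klt singularity has a normal abelian subgroup, of index at most some $c(n)$, whose action becomes toroidal after extracting log canonical places of an invariant boundary. His proof gives no estimate for $c(n)$. We show that the smallest such constant satisfies $2^{2^{n-2}}\leq c(n)\leq 2^{2^{Cn}}$ for an absolute constant $C$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

By Jordan's theorem, a finite group fixing a smooth point is diagonalizable after passing to a subgroup whose index is bounded in terms of the dimension. Much of this picture survives for klt singularities. Their regional fundamental groups are finite~\cite{Xu14,Bra21}, and they have abelian subgroups of bounded index~\cite{BFMS22}. In~\cite[Theorem 1]{Mor21}, Moraga found a substitute for diagonalization: a subgroup of bounded index acts through a torus along an intersection of log canonical places.

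The bound in Moraga's theorem comes from the boundedness of complements and of Fano varieties~\cite{Bir19,Bir21}, and the argument says nothing about its size. In this article, we determine its order of growth.

\subsection{Toroidalization with doubly exponential index}

A coefficient is \emph{standard} if it equals $1-1/l$ for a positive integer $l$. Our main theorem is the following.

\begin{introthm}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $(X,\Delta;x)$ be a klt singularity of dimension $n\geq 2$ with standard coefficients, and let $G\leqslant{\rm Aut}(X,\Delta;x)$ be a finite group. Then there exist:
\begin{enumerate}
\item[(i)] a normal abelian subgroup $A\triangleleft G$, of rank $r\leq n$, with
\[[G:A]\leq 2^{2^{Cn}},\]
\item[(ii)] a $G$-invariant boundary $B\geq\Delta$ with $(X,B;x)$ log canonical, and
\item[(iii)] an $A$-equivariant projective birational morphism $\pi\colon Y\to X$,
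\end{enumerate}
with these properties:
\begin{enumerate}
\item $\pi$ has exactly $r$ exceptional prime divisors $E_1,\dots,E_r$, and they are $A$-invariant log canonical places of $(X,B)$ with center $x$;
\item $A$ fixes pointwise a component $Z$ of $E_1\cap\dots\cap E_r$;
\item $(Y,E_1+\dots+E_r)$ is log smooth at the generic point of $Z$, and $A$ acts on the completed local ring there through an embedding $A<\mathbb G_m^r$.
\end{enumerate}
\end{introthm}

For $\Delta=0$ and an unspecified bound in (i), this is~\cite[Theorem 1]{Mor21}. Let $c(n)$ be the smallest constant for which that theorem holds. The double exponential cannot be avoided.

\begin{introthm}\label{thm:growth}
For every $n\geq 2$ we have $2^{2^{n-2}}\leq c(n)\leq 2^{2^{Cn}}$. In particular, $\log\log c(n)$ has order of growth $n$.
\end{introthm}

We do not determine the best value of $C$, and we do not treat the version for generalized pairs in~\cite{Mor21}.

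\subsection{Fundamental groups and regularity}

The \emph{regularity} of a klt singularity $(X,\Delta;x)$ is the largest dimension of the dual complex of a log canonical germ $(X,B;x)$ with $B\geq\Delta$. Here we compute it \'etale locally. We obtain the order of growth of the constant in~\cite[Theorem 7]{Mor21}.

\begin{introcor}\label{cor:pi1}
Let $(X,\Delta;x)$ be a complex klt singularity of dimension $n\geq2$ and regularity $\rho$, with standard coefficients. Then $\pi_1^{\rm reg}(X,\Delta;x)$ has a normal abelian subgroup of rank at most $\rho+1$ and index at most $2^{2^{Cn}}$. For $\rho=0$, no bound smaller than $2^{2^{n-2}}$ is valid.
\end{introcor}

\subsection{Divisors with small log discrepancy}

We treat the elements of $G$ one at a time. Twisting a Koll\'ar component by $g\in G$ gives a Calabi--Yau fibration over a curve. A vertical divisor of small log discrepancy in this fibration shows that a bounded power of $g$ fixes pointwise a divisor whose log discrepancy on the quotient is small (Proposition~\ref{prop:twist}). All such divisors are log canonical places of a single complement (Theorem~\ref{thm:gap}). Their inertia groups therefore lie in one normal abelian subgroup $A$, and the elements of $G/A$ have bounded order.

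Most of the article makes these two inputs quantitative. Their qualitative forms follow from Birkar's solution of the McKernan--Shokurov conjecture~\cite{Bir23} and from the ACC theorems of~\cite{HMX14}, as used in~\cite{Bir19}. Likewise, Proposition~\ref{prop:lct} and Corollary~\ref{cor:fano} are quantitative forms of results in~\cite{Bir19,Bir21}. Explicit estimates are known for conic bundles~\cite{HJL22} and toric fibrations~\cite{Che23}. In each fixed dimension, \cite{BDY26} gives bounds for volumes and thresholds of $\epsilon$-lc Fano pairs which are polynomial in $\epsilon$. We need control of the dependence on the dimension, so we prove the required estimates directly, without using these boundedness or ACC theorems.

Section~\ref{sec:fib} uses the cutting of non-klt centers from~\cite{AS95}, and the idea from~\cite{EKL95,AI20} that a jump in multiplicities at a general point produces a fibration. The use of $\pp^1$-links and the final extraction follow~\cite{Mor21}. The lower bound uses Sylvester's sequence, as do the examples in~\cite{ETW23}.

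\section{Preliminaries}

In this section, we fix conventions and state the results that we quote. We work over $\cc$. By the Lefschetz principle, the algebraic statements then hold over every algebraically closed field of characteristic zero. Divisors have rational coefficients. The letter $C$ denotes an absolute positive integer, which may grow from one occurrence to the next. We use the minimal model program~\cite{BCHM10}, also equivariantly, and the terminology of~\cite{Kol13}.

\subsection{Valuations and complements}

A \emph{valuation} is a positive rational multiple of $\ord_E$ for a prime divisor $E$ on some model. We identify $E$ with $\ord_E$. For a sub-pair $(Y,B)$, we write $a=a_{Y,B}$ for the log discrepancy, extended homogeneously to valuations. It is preserved by crepant generically finite covers. We keep the letter $B$ for the crepant sub-boundary on higher models and for its restriction to generic fibers. Other divisors are pulled back. Round-ups are always taken on a sufficiently high log smooth model, and $\pol(x)$ is the polar divisor of a function $x$ on such a model.

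Let $k$ be a subfield of $K=\cc(Y)$ containing $\cc$. A valuation is \emph{$k$-horizontal} if it is trivial on $k$. If $a>0$ on the $k$-horizontal valuations, then for a valuation $u$ of $k$ we put
\[a(u)=\min\{a(w)\mid w|_k=u\}.\]
This is a log canonical threshold, so the minimum is attained.

A \emph{complement} of a projective pair $(X,\Delta)$ is a divisor $B\geq\Delta$ such that $(X,B)$ is lc and $K_X+B\sim_\qq0$. On a $\qq$-factorial Fano type variety, every divisor has an MMP and nef divisors are semiample. A complement on the output of a $-(K_X+\Delta)$-MMP pulls back crepantly to a complement of $(X,\Delta)$, by the negativity lemma.

\subsection{Vanishing and norms}

We call a projective sub-pair $(Y,B)$ \emph{admissible} if $-(K_Y+B)$ is semiample. The sections of $\oo(\lceil-B\rceil)$ over an open set are the functions $f$ with $a(w)+w(f)>0$ for all $w$ centered there. We use Koll\'ar's vanishing theorem in the following form.

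\begin{theorem}[{see~\cite[Theorem 6.3]{Fuj11}}]\label{thm:van}
Let $(Y,B)$ be admissible and log smooth. Let $\pi\colon Y\to\Sigma$ and $q\colon\Sigma\to S$ be projective surjective morphisms, and let $N$ be a $q$-nef and $q$-big Cartier divisor. Then $R^1q_*\big(\pi_*\oo(\lceil-B\rceil)\otimes\oo(N)\big)=0$.
\end{theorem}

Let $\phi\colon W\to\pp^j$ be a generically finite surjection from a smooth projective variety, and let $M=\phi^*\oo(1)$. For $D\geq 0$, the \emph{norm} $\phi^*\phi_*D$ is $\qq$-linearly equivalent to $(D\cdot M^{j-1})M$. It is at least $D$ along every divisor not contracted by $\phi$. If $D$ is nef, then it is at least $D$ everywhere, by the negativity lemma. At a point where $\phi$ is \'etale, the multiplicity of $D$ is at most $D\cdot M^{j-1}$.

\subsection{Adjunction}

\begin{lemma}\label{lem:adj}
Let $Y$ be normal and projective, and let $\Gamma$ be an effective integral divisor with $K_Y+\Gamma$ $\qq$-Cartier. Let $F$ be a stratum at whose generic point $(Y,\Gamma)$ is reduced and log smooth; we allow $F=Y$. Let $\Theta\leq\Gamma$ be the support of an effective $\qq$-Cartier divisor not containing $F$. Then, on some normal birational model $F'\to F$, adjunction gives $(K_Y+\Gamma)|_{F'}=K_{F'}+\Gamma'$, where $\Gamma'$ is at least the reduced preimage of $\Theta$.
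\end{lemma}

\begin{proof}
Take a dlt blow-up which is an isomorphism at the generic point of $F$, as in~\cite[Section 3]{Fuj21}. It is $\qq$-factorial, all exceptional divisors have crepant coefficient at least one, and the reduced support of the crepant boundary is dlt. The strict transform $F'$ is a stratum of this dlt pair. The preimage of $\Theta$ is a union of boundary components not containing $F'$. The claim follows from dlt adjunction.
\end{proof}

\subsection{Finite groups}

\begin{lemma}\label{lem:groups}
Let a finite group $H$ act faithfully on a rationally connected projective variety of dimension at most $n$. If all its elements have order at most $Q\geq2$, then $\log|H|\leq C(n\log Q)^2$.
\end{lemma}

\begin{proof}
By~\cite[Corollary 11]{KZ24}, an abelian $p$-group acting faithfully on such a variety has rank at most $2n$. So abelian subgroups of $H$ have order at most $Q^{2n}$. By~\cite{Pyb97}, every finite group $H$ has an abelian subgroup of order at least $2^{c\sqrt{\log|H|}}$, with $c>0$ absolute.
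\end{proof}

Pyber's theorem depends on the classification of finite simple groups. We use the classification nowhere else.

\section{Towers of curves}

In this section, we study log discrepancies by adding one variable at a time. The basic step combines Theorem~\ref{thm:van} with Dirichlet approximation.

\begin{lemma}\label{lem:step}
Let $(Y,B)$ be admissible. Let $k$ be algebraically closed in $K=\cc(Y)$, and assume that $a>0$ on $k$-horizontal valuations. Let $x\in K\setminus k$, and suppose that on the generic fiber $h^0(Y_k,\lceil-B\rceil+\pol(x))\leq p$. Then, for every prime divisor $u$ of $k$ and every integer $Q\geq1$, there is an extension $v$ of $u$ to $k(x)$ whose ramification index $e$ satisfies
\[e\leq pQ\qquad\text{and}\qquad e\,(a(v)-a(u))\leq 2p/Q.\]
\end{lemma}

\begin{proof}
Let $\oo$ be the valuation ring of $u$ and $t$ a uniformizer. Adding a multiple of $\ddiv(t)$ to $B$, we may assume that $a(u)=0$. Extend $u$ to $\bar k$. The valuations of $k(x)$ over $u$ are the restrictions of
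\[v_{\theta,r}\Big(\sum c_i(x-\theta)^i\Big)=\min_i\,(u(c_i)+ir),\qquad \theta\in\bar k,\ r\in\qq.\]
Write $a(\theta,r)\geq0$ for the value of $a$ there. A finite extension of $k$ changes neither $p$ nor these values. In Steps 2 and 3 we make such extensions, rescale $u$, and change $x$ affinely when convenient.

\emph{Step 1: A sheaf with little cohomology.}
Let $\Sigma\to\pp^1_\oo$ be a normal projective birational model, and let $N$ be the pullback of the section at infinity. We may assume that there is a morphism $\pi\colon Y_\oo\to\Sigma$. Put
\[\mathcal E=\pi_*\oo(\lceil-B\rceil+\pi^*N),\qquad \mathcal L=\mathcal E\cap k(x).\]
Since $H^1(\mathcal E)=0$, we have $h^0(\mathcal E/t\mathcal E)\leq p$. The sheaf $\mathcal L/t\mathcal L$ embeds in $\mathcal E/t\mathcal E$. On the generic fiber $\mathcal L=\oo(Z)$, with $Z\geq0$ and $\deg Z<p$. By flatness $\chi(\mathcal L/t\mathcal L)>0$. Therefore
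\begin{equation}\label{eq:small}
h^0(\mathcal L/t\mathcal L)\leq p\qquad\text{and}\qquad h^1(\mathcal L/t\mathcal L)\leq p.
\end{equation}

\emph{Step 2: We have $|a(\theta,r_0)-a(\theta,r_1)|\leq2p|r_0-r_1|$.}
We may assume that $\theta=0$, $r_0=0$, $r_1=l\in\zz_{>0}$, and that the numbers $a_i=a(\theta,r_i)$ are integers. Let $\Sigma$ be the blow-up of $(x,t^l)$. Its special fiber is a reduced union of two lines $P_0,P_1$, with $P_0\cdot P_1=1/l$. We have $\mathcal L\subset\oo(D)$ for
\[D=\bar Z+(a_0-1)P_0+(a_1-1)P_1,\]
with equality in codimension one. Hence $\mathcal L/t\mathcal L$ surjects onto a line bundle on $P_i$ of degree at most $D\cdot P_i\leq p-1+(a_{1-i}-a_i)/l$. The bound on $h^1$ gives $(a_i-a_{1-i})/l\leq2p$.

\emph{Step 3: There is a zero of $a$ with few conjugates.}
Choose $(\theta,r)$ with $a(\theta,r)=0$. Suppose that the closed disc $\{z\mid u(z-\theta)\geq r\}$ has more than $p$ conjugates under the decomposition group of $u$. Let $r'<r$ be the largest number for which the corresponding closed disc has at most $p$ conjugates. Then $r'$ is rational, and the open disc $\{u(z-\theta)>r'\}$ has more than $p$ conjugates. We claim that $a(\theta,r')=0$.

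Suppose not. Choose $x$ so that all these discs lie strictly inside the unit disc. Let $\Sigma\to\pp^1_\oo$ be the normalized graph of the functions $(x-\sigma\theta)/t^{r'}$, where $\sigma\theta$ runs over the conjugates. The new components $P_\sigma$ of the special fiber correspond to the $v_{\sigma\theta,r'}$. The centers of the $v_{\sigma\theta,r}$ are more than $p$ distinct closed points. Each lies on no component other than its $P_\sigma$, and none lies on $N$.

The function $t$ is a global section of $\mathcal L$. Its class in $\mathcal L/t\mathcal L$ is supported where $1\notin\mathcal L$. This support contains the above points, but not the generic point of any $P_\sigma$. So it has more than $p$ isolated points, contradicting~\eqref{eq:small}. This proves the claim.

\emph{Step 4: Approximation.}
By Step 3, we may assume that $a(\theta,r)=0$ and that the disc has at most $p$ conjugates. Replace $\theta$ by the mean of its conjugates in the disc. Then $\theta$ has at most $p$ conjugates, so $k(\theta)$ has ramification index $e_0\leq p$ at $u$. By Dirichlet's theorem, there are $1\leq q\leq Q$ and $r''\in\frac1{qe_0}\zz$ with $|r-r''|\leq1/(qe_0Q)$. The restriction of $v_{\theta,r''}$ has $e\leq qe_0$, and Step 2 finishes the proof.
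\end{proof}

\begin{definition}\label{def:tower}
Let $(Y,B)$ be admissible. A \emph{tower} is a chain $K=K_0\supset K_1\supset\dots\supset K_f$ of subfields algebraically closed in $K$, such that the generic fiber $F_j$ over $K_j$ has dimension $j$ and $a>0$ on $K_f$-horizontal valuations. Fix a base point free and big divisor $M$ on $F_f$. Integers $d_1,\dots,d_f\geq10$ are \emph{degrees} of the tower if
\[(\lceil-B\rceil+M)\cdot M^{j-1}\cdot F_j\leq d_j\qquad(1\leq j\leq f).\]
Its \emph{weight} is $\Lambda=\prod_jd_j^{2^{f-j}}$. We also put $p_j=\prod_{i\leq j}d_i^2$, and we let $\Gamma_j$ be the smooth projective $K_j$-curve with function field $K_{j-1}$.
\end{definition}

Let $N$ be an integral divisor with $N\cdot M^{i-1}\cdot F_i\leq d_i$ for $i\leq j$, and let $N'$ be the pullback of an effective divisor of degree at most $d_j$ on $\Gamma_j$. After subtracting $2d_j+1$ general geometric fibers of $F_j\to\Gamma_j$, the divisor $N+N'$ has negative degree. Restricting to these fibers and using induction, we get
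\begin{equation}\label{eq:h0}
h^0(F_j,N+N')\leq(2d_j+1)\,h^0(F_{j-1},N)\leq p_j.
\end{equation}

\begin{proposition}\label{prop:tower}
Consider a tower of weight $\Lambda$, and let $0<\epsilon\leq1/2$. Put $\epsilon_0=\epsilon$ and $\epsilon_j=\epsilon_{j-1}^2p_j^{-5}$, so that $\epsilon_f\geq\epsilon^{2^f}\Lambda^{-20}$. If $u$ is a prime divisor of $K_j$ with $0\leq a(u)\leq\epsilon_j$, then some prime divisor $E$ of $K$ over $u$ has $a(E)\leq\epsilon$.
\end{proposition}

\begin{proof}
We use induction on $j$, the case $j=0$ being clear. A general complete intersection curve of $|M|$ on $F_j$ dominates $\Gamma_j$. It carries a non-constant function of degree at most $d_j$. Some coefficient $x$ of its characteristic polynomial over $K_{j-1}$ is non-constant, and $x$ has degree at most $d_j$ on $\Gamma_j$.

By~\eqref{eq:h0}, Lemma~\ref{lem:step} applies with $p=p_j$ and $Q=\lceil4p^2/\epsilon_{j-1}\rceil$. Take an extension of the resulting $v$ to $K$ which computes $a(v)$, and let $u'$ be the prime divisor of $K_{j-1}$ under it. Since $[K_{j-1}:K_j(x)]\leq p$, we have
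\[0\leq a(u')\leq p\,(pQ\epsilon_j+2p/Q)\leq\epsilon_{j-1}.\qedhere\]
\end{proof}

\begin{proposition}\label{prop:lct}
Consider a tower of weight $\Lambda$, and assume that $a(E)\geq1$ for all $K_f$-horizontal prime divisors. Let $\phi\colon F_f\to\pp^f$ be given by general sections of $M$. Then $a_{\pp^f}(w)\leq\Lambda^Ca(w)$ for all valuations $w$ on the geometric generic fiber $F_f$.
\end{proposition}

\begin{proof}
Take $\epsilon=1/2$ above, and put $\delta_0=1$ and $\delta_j=\delta_{j-1}\epsilon_j$. We show by induction that
\[a(w)\geq\delta_j\,w(D)\]
for all effective $D\sim_\qq M$ on $F_j$. We work over $\bar K_j$. For $w$ horizontal over $\Gamma_j$, this is the inductive hypothesis. So let $w$ lie over a point $u\in\Gamma_j$ with uniformizer $t$.

Put $s=\delta_{j-1}/2$, and choose $M_0\in|M|$ with $w(M_0)=0$. The sub-boundary $B'=B+sD-sM_0$ is admissible, and its horizontal log discrepancies are positive. Let $\mathcal E'\subset\mathcal E$ be the direct images on $\Gamma_j$ of $\oo(\lceil-B'\rceil)$ and $\oo(\lceil-B\rceil+M_0)$. The function $1$ is a section of $\mathcal E$ which lies in $\mathcal E'$ generically, so it generates a torsion subsheaf of $\mathcal E/\mathcal E'$. Since $H^1(\mathcal E'(u))=0$, this subsheaf has length at most $h^0(\mathcal E(u))\leq p_j$. Thus $t^{p_j}\in\mathcal E'_u$, and
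\[s\,w(D)<a(w)+p_j\,w(t).\]
By Proposition~\ref{prop:tower} we have $a(u)>\epsilon_{j-1}$, so $w(t)\leq a(w)/\epsilon_{j-1}$. As $\epsilon_j\leq\epsilon_{j-1}/(4p_j)$, this completes the induction. Note that $\delta_f\geq\epsilon_f^2\geq\Lambda^{-C}$ for $f\geq 1$.

Now choose an effective $B_0\sim_\qq-(K_{F_f}+B)$, and set
\[D=K_{F_f/\pp^f}+B+B_0+\phi^*\phi_*\lceil-B\rceil.\]
Then $D\sim_\qq bM$ with $b\leq f+1+d_f$. It is effective along the divisors not contracted by $\phi$, hence effective. Finally, $a_{\pp^f}(w)\leq a(w)+w(D)\leq(1+b/\delta_f)\,a(w)$.
\end{proof}

\section{Fibrations with fibers of small volume}\label{sec:fib}

In this section, we construct a fibration whose fibers carry a tower of controlled weight and whose base is large.

\begin{notation}\label{not:setting}
Let $Y$ be a normal projective variety of dimension $n\geq1$, with $K_Y$ $\qq$-Cartier. Let $L$ be an effective ample $\qq$-Cartier Weil divisor with support $\Theta$, let $(Y,B)$ be a sub-pair, and let $R$ be a positive integer. We assume that:
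\begin{enumerate}
\item $|L|$ defines a generically finite map, and $L-K_Y$ is nef;
\item $K_Y+B\sim_\qq-\lambda L$ with $0\leq\lambda\leq1$, and $R(K_Y+B)$ is Cartier outside $\Theta$;
\item $a(E)\geq1$ for every prime divisor $E$ over $Y$.
\end{enumerate}
Let $M$ be the free part of $|L|$ on a resolution, and put $\Omega_0=R(100n)^n$.

A \emph{fibration} is a subfield $k_F$ algebraically closed in $K=\cc(Y)$. We denote it by its generic, or very general, fiber $F$ on a smooth model. Thus $F\subset W$ means $k_W\subset k_F$. We allow $F$ to be a point or $Y$. For a subvariety $W$ through a very general point, put $\vol(W)=L^{\dim W}\cdot W$. Let $T(W)$ be the supremum of the multiplicities, at a very general point, of the effective divisors $D\sim_\qq L$ on a resolution of $W$.
\end{notation}

\begin{theorem}\label{thm:fib}
There are a fibration $F$ and an integer $\Omega$, with $\Omega_0\leq\Omega\leq(2R)^{C^n}$, such that:
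\begin{enumerate}
\item $\vol(F)\leq\Omega$, and on $F$ we have $w(D)\leq\Omega\,a(w)$ for every valuation $w$ and every effective $D\sim_\qq L$;
\item if $\Phi\supsetneq F$ is a fibration and $\mu\in\qq_{\geq0}$ satisfies $\lambda+\mu>\Omega^{-6}$, then $h^0(\Phi,\lceil-B+\mu L\rceil)\geq2$.
\end{enumerate}
\end{theorem}

We start with two inequalities. Since $L-M$ is effective, $T(W)\leq L\cdot M^{\dim W-1}\cdot W\leq\vol(W)$. If $F\subsetneq W$ are fibrations and $s=\dim W-\dim F$, then filtering sections by their order along $F$ gives
\begin{equation}\label{eq:vol}
\vol(W)\leq2^n\,T(W)^s\vol(F).
\end{equation}
On each fiber, we write $N=K+\lceil L\rceil+(n+1)M$, where $K$ is its canonical divisor. This is compatible with restriction to smaller fibers.

\begin{lemma}\label{lem:deg}
Let $W$ be a fibration of dimension $j\geq1$, and let $d\geq\max\{\Omega_0,\vol(W)\}$. Then $(\lceil-B\rceil+M)\cdot M^{j-1}\leq d^3$ and $N\cdot M^{j-1}\leq d^3$ on $W$.
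\end{lemma}

\begin{proof}
Let $\gamma\subset W$ be a general complete intersection curve of $|M|$, so $L\cdot\gamma\leq d$. Its image under $|L|$ has degree at most $d$, hence is cut out generically by hypersurfaces of degree $d$. So there are $D_1,\dots,D_{n-1}\in|dL|$ on $Y$ which meet transversally along $\gamma$ at its generic point. Let $\Theta_W$ be the reduced preimage of $\Theta$. Lemma~\ref{lem:adj}, applied to $L+\sum D_i$, gives
\[(K_W+\Theta_W)\cdot\gamma\leq2g(\gamma)-2+\Theta_W\cdot\gamma\leq(n+1)d^2.\]
In particular, $\Theta_W\cdot\gamma\leq(n+1)d^2+2$. It remains to note that $\lceil L\rceil\leq L+\Theta_W$, that $\lceil-B\rceil\leq-RB+\Theta_W$, and that $-B\equiv K_W+\lambda L$.
\end{proof}

\subsection{Non-klt centers}

We use the following observation twice. Let $\mathcal W\to S$ be a smooth projective family of varieties over a smooth base. Let $a$ be the log discrepancy of a relatively log smooth sub-boundary with coefficients less than one, and let $D\geq0$ be a divisor on $\mathcal W$. Let $w$ be centered on $\mathcal W$, with restriction $u$ to $S$. Over ${\rm Spec}\,\oo_u$, write $D=D'+D''$, where $D''$ is a multiple of the special fiber and $D'$ does not contain it. If $u$ is trivial, put $D'=D$ and $a_S(u)=0$. Suppose that
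\begin{equation}\label{eq:sat}
a(w)\leq w(D)\qquad\text{and}\qquad2w(D')\leq a(w)-a_S(u).
\end{equation}
Then $w(D'')$ is positive and at least $a_S(u)$. So $u$ is non-trivial, and \emph{$(\mathcal W,D)$ is not klt along the whole preimage of the center of $u$}.

\begin{lemma}\label{lem:cut}
Let $\Phi$ be a normal projective variety of dimension at most $n$, with an ample divisor $L$, and let $\tau\geq1$ be an integer. There is a fibration $F$ of $\Phi$ such that:
\begin{enumerate}
\item $T(F)\leq(3n)^n\tau$;
\item every subvariety $W$ through a very general point with $T(W)\leq\tau$ lies in a fiber;
\item if $F\neq\Phi$, then a very general fiber is a component of the non-klt locus of an effective $D\sim_\qq\theta L$ with $\theta\leq1/(2\tau)$.
\end{enumerate}
Here non-klt loci are computed on the smooth locus of $\Phi$.
\end{lemma}

\begin{proof}
Fix a countable algebraically closed field of definition $k_0$. Call a point \emph{generic} if it lies on no proper $k_0$-subvariety. Put $\tau_j=(3n)^j\tau$, and start with $F=\Phi$ and $D=0$.

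Suppose that $j=\dim F$ and $T(F)>\tau_j$. We cut $F$ down as in~\cite[Section 10.4]{Laz04}. If $D\neq0$, scale it to be exactly lc at the generic point of $F$. Choose $D_1\sim_\qq L$ whose restriction to $F$ has multiplicity greater than $\tau_j$ at a very general point $x\in F$, and which is general away from $F$. (Sections on the normalization descend to $F$ after multiplication by a fixed section of the conductor, and then extend to $\Phi$.) For small $\eta>0$, the non-klt locus of $(1-\eta)D+(j/\tau_j)D_1$ near $x$ is a proper subset of $F$ containing $x$. Replace $D$ by this divisor, and $F$ by a component through $x$.

The process stops with $T(F)\leq\tau_j$, where $j=\dim F$. At that point $D\sim_\qq\theta L$ with $\theta\leq\sum_{i>j}n/\tau_i\leq1/(2\tau_j)$. We may assume that $F\neq\Phi$. Fix a generic point $x\in F$ lying on no other component of the non-klt locus.

Let $W$ contain a generic point and satisfy $T(W)\leq\tau_j$. Let $S$ be the $k_0$-closure of its Hilbert point. The universal family $\mathcal W\to S$ dominates $\Phi$. We claim that $W_s\subset F$ whenever $(s,x)$ is a generic point of $\mathcal W$.

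To see this, resolve $\mathcal W$ and shrink $S$ so that the family is smooth. The map $\mathcal W\to\Phi$ is smooth at $(s,x)$, so the pullback of $D$ has a non-klt place $w$ whose center contains $(s,x)$. The center of $w$ on $\mathcal W\times_S{\rm Spec}\,\oo_u$ then dominates $\mathcal W_{k_0}$. Hence the restriction of $D'$ to the special fiber has multiplicity at most $\theta T(W)\leq1/2$ there. Inversion of adjunction gives~\eqref{eq:sat}. So $W_s$ lies in the non-klt locus of $D$, which proves the claim.

For $W=F$, the claim shows that $\mathcal W\to\Phi$ is birational. Thus $F$ is a fiber of a fibration defined over $k_0$. Any $W$ as in (2) is conjugate over $k_0$ to such a $W_s$, so it lies in a fiber.
\end{proof}

\subsection{Intermediate fibrations}

The next lemma extends a tower without changing the degrees of its existing steps. This is what keeps the exponent in Theorem~\ref{thm:main} linear in $n$.

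\begin{lemma}\label{lem:pencil}
Let $F\subsetneq W$ be fibrations, with $s=\dim W-\dim F$ and $\dim F\geq1$. Let $d_0,\Omega,d$ be integers with $\Omega_0\leq d_0\leq\Omega$, such that
\[\vol(F)\leq d_0,\quad h^0(F,N)\leq\Omega,\quad T(W)>d_0^8,\quad d\geq\max\{\vol(W),\Omega^{10s}\}.\]
Then, for some $e\geq1$, there are fibrations $W=W_0\supset W_1\supset\dots\supset W_e\supset F$ with $\dim W_i=\dim W-i$ and $\vol(W_i)\leq d^{9^e}$.
\end{lemma}

\begin{proof}
Put $j=\dim W$, $k=k_W$ and $c=d_0^3$. Regard $W$ as a $k$-variety. Let $x\in W(K)$ be the tautological point, and $F_x$ the fiber through it. For a subspace $V\subset H^0(W,N)$, let $V_i\subset V\otimes K$ consist of the sections with multiplicity at least $i$ at $x$. Let $U_i$ consist of those with multiplicity at least $i$ along $F_x$. The space $U_i$ is defined over $k_F$.

The leading coefficients of a section along $F_x$ are sections of $N|_F$. By Lemma~\ref{lem:deg}, a non-zero one has multiplicity at most $c$ at $x$. Hence
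\[V_{i+c}\subset U_i\subset V_i.\]

\emph{Step 1: We can choose $V$ with $\dim V\leq d$ and $V_{1+jc}\neq0$.}
Put $b=1+(j+1)c$. Since $T(W)>d_0^8$, there is an effective $D\sim_\qq L/2$ with multiplicity at least $b+j$ at $x$. The multiplier ideal $\mathcal J$ of $\lceil L\rceil-L+D$ is contained in $\mathfrak m_x^b$. By Nadel vanishing, $h^0(\mathcal J(K_W+\lceil L\rceil+iM))$ is a polynomial of degree $j$ in $i\geq0$. So it is non-zero for some $i\leq j$. Thus $U_{1+jc}\neq0$ for $V=H^0(W,N)$. Vanishing to order $1+jc$ along $F_x$ imposes at most $(1+jc)^s\Omega<d$ conditions. If $h^0(W,N)>d$, we may therefore take any subspace of dimension $d$.

\emph{Step 2: A subvariety defined over $k_F$.}
For $i=1,1+c,\dots,1+jc$, the dimension of $\Bs V_i$ at $x$ is non-decreasing and lies between $0$ and $j-1$. So two consecutive values agree. Hence, for some $i\leq d$, the loci $\Bs V_i$ and $\Bs U_i$ have a common irreducible component $Z\ni x$, of codimension $e\geq1$. Since $k_F$ is algebraically closed in $K$, the variety $Z$ is defined over $k_F$.

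\emph{Step 3: The degree of the family $Z$.}
Let $\phi\colon W\to\pp^j$ be given by general sections of $M$, with affine coordinates $z_1,\dots,z_j$. Taking the norm of a member of $|N|$, we may regard $V$ as a subspace of $H^0(d^3M)$. This does not change the base loci near $x$.

The branch divisor of $\phi$ has an equation $\rho(z)$ of degree at most $N\cdot M^{j-1}\leq d^3$. Vector fields tangent to the branch divisor lift to $W$ along the divisors not contracted by $\phi$. So each operator $\rho\,\partial/\partial z_l$ maps $H^0(qM)$ to $H^0((q+d^3)M)$. It follows that $V_i$ is the kernel of a matrix with at most $d$ columns and with entries in $H^0(d^4M)$. By Cramer's rule, it is spanned by vectors with entries in $H^0(d^5M)$.

Let $M_1,M_2$ be the two pullbacks of $M$ to $W\times W$, where the first factor parametrizes $x$. The closure $\mathcal Z$ of $Z$ is a codimension $e$ component of the common zero locus of sections of $d^5M_1+d^3M_2$. Cutting by one section at a time, we get
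\[\mathcal Z\cdot M_1^{j-1}M_2^{j-e+1}\leq e\,d^5d^{3(e-1)}(M^j)^2\leq d^{8e}.\]

\emph{Step 4: Conclusion.}
By Step 3, each ratio $y$ of Chow coordinates of $\phi_*Z$ satisfies $\pol(y)\cdot M^{j-1}\leq d^{8e}$. These ratios lie in $k_F$. The cycle $\phi_*Z$ has dimension $j-e$ and contains the generic point $\phi(x)$ of $\pp^j_k$. So $e$ of the ratios, say $y_1,\dots,y_e$, are algebraically independent over $k$. Let $W_i$ be given by the algebraic closure of $k(y_1,\dots,y_i)$ in $K$. Each $\pol(y_l)$ is nef, hence bounded by its norm. Thus $\vol(W_i)\leq d\cdot d^{8e^2}\leq d^{9^e}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fib}]
\emph{Step 1: Construction of $F$.}
Start with $F$ a point, $\Omega=\Omega_0$, and the empty tower. Given $F$ and $\Omega$, choose a fibration $F'\supset F$ of maximal dimension subject to
\[\vol(F')\leq d_0:=\Omega^{10^s},\qquad\text{where } s=\dim F'-\dim F.\]
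A fibration $W\supsetneq F'$ with $\dim W-\dim F'=s'$ has $\vol(W)>d_0^{10^{s'}}$. So~\eqref{eq:vol} gives
\begin{equation}\label{eq:stable}
T(W)>d_0^8\qquad\text{for all fibrations }W\supsetneq F'.
\end{equation}
If $s=0$, we stop. Otherwise, we extend the tower from $F$ to $F'$. If $F$ is a point, we cut $F'$ by general pencils in $|M|$, which does not increase the volume. If $F$ is not a point, then it satisfies~\eqref{eq:stable} from the previous round, and we apply Lemma~\ref{lem:pencil} repeatedly, starting from $W=F'$.

In both cases, all new fibers have volume at most $d=\Omega^{90^s}$. By Lemma~\ref{lem:deg}, we may take $d^3$ as their degrees. Let $\Lambda'$ be the weight of the extended tower. Put $\Omega'=(\Lambda')^{C+1}$, with $C$ as in Proposition~\ref{prop:lct}. Then $\Omega'\geq d_0(\Lambda')^C$, and $h^0(F',N)\leq\Omega'$ by~\eqref{eq:h0}. The old weight is at most $\Omega$, so $\Lambda'\leq(\Omega d^3)^{2^s}$. Hence $\Omega'\leq\Omega^{C_1^s}$ for an absolute $C_1$. Replace $(F,\Omega)$ by $(F',\Omega')$ and repeat.

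At the end, $\Omega\leq\Omega_0^{C_1^n}\leq(2R)^{C^n}$. Put $f=\dim F$, and let $\delta=\vol(F)/\Omega<1$. By Proposition~\ref{prop:lct}, we have $a\geq\delta\,a_{\pp^f}$ on $F$. An effective $D\sim_\qq L$ is bounded by its norm, which comes from a divisor of degree at most $\vol(F)$ on $\pp^f$. So $w(D)\leq\vol(F)\,a_{\pp^f}(w)\leq\Omega\,a(w)$. This proves (1).

\emph{Step 2: The fibers are non-klt centers in $\Phi$.}
Apply Lemma~\ref{lem:cut} to $Y$ with $\tau=\Omega^7$. Since $T(F)\leq\Omega$, the resulting fibration contains $F$. It equals $F$ by~\eqref{eq:stable}, which now holds with $d_0=\Omega$. So every subvariety through a very general point with $T\leq\Omega^7$ lies in a fiber $F$.

Now apply the lemma to the normalized image of $\Phi$ in $Y$, with $\tau=\Omega^6$. Its fibers contain $F$ and have $T\leq\Omega^7$, so they equal $F$. We obtain divisors $D_1,D_2$ having very general fibers $F_1,F_2$ as non-klt components. Choosing $(D_1,F_1)$ and $(D_2,F_2)$ independently in one family, we have $F_1\not\subset D_2$ and $F_2\not\subset D_1$. So both fibers are components of the non-klt locus of $D=D_1+D_2\sim_\qq\theta L$, where $\theta\leq\Omega^{-6}$.

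\emph{Step 3: These centers are isolated.}
Pass to a smooth model $\Phi\to S$ with fiber $F$. Over an open subset of $S$, containing the images of $F_1$ and $F_2$, the function $(a-\delta a_{\pp^f\times S})/(1-\delta)$ is the log discrepancy of a relatively log smooth sub-boundary with coefficients at most one. For $w$ centered over this open set, with restriction $u$, we therefore have
\[a(w)-a_S(u)\geq\delta\,\big(a_{\pp^f\times S}(w)-a_S(u)\big).\]
Over $\oo_u$, the divisor $D'$ is nef, so it is bounded by its norm. Its image in $\pp^f_{\oo_u}$ has degree at most $\theta\vol(F)$ and does not contain the special fiber. By inversion of adjunction on $\pp^f_{\oo_u}$,
\[w(D')\leq\theta\vol(F)\big(a_{\pp^f\times S}(w)-a_S(u)\big)\leq\theta\Omega\,\big(a(w)-a_S(u)\big).\]
Suppose that $a(w)\leq w(D)$ and that the center of $w$ meets $F_1$. Then~\eqref{eq:sat} holds, so $(\Phi,D)$ is not klt along the preimage of the center of $u$. This preimage contains $F_1$, hence equals it. So the center of $w$ lies in $F_1$.

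\emph{Step 4: Lifting.}
Let $\mathcal F=\oo_\Phi(\lceil-B+\mu L\rceil)$. Let $\mathcal F'\subset\mathcal F$ be the subsheaf of functions $h$ with $a(w)+w(\mu L)+w(h)>w(D)$ for all $w$. Since $\lambda+\mu>\theta$, Kawamata--Viehweg vanishing gives $H^1(\mathcal F')=0$. The support of the class of $1$ in $\mathcal F/\mathcal F'$ contains $F_2$, and by Step 3 it has $F_1$ as a connected component. Hence $h^0(\mathcal F)\geq h^0(\mathcal F/\mathcal F')\geq2$.
\end{proof}

\section{Small log discrepancies}

In this section, we prove the two estimates needed for finite actions. Both come from the following proposition.

\begin{proposition}\label{prop:sections}
Let $Y$ be a normal projective variety of dimension $n$. Let $H$ be an effective ample $\qq$-Cartier Weil divisor which is a multiple of its support $\Theta$. Let $\omega$ be a rational $n$-form with $\ddiv(\omega)+\Theta=\pm H$, and put $B=-\ddiv(\omega)-2H$. If $a_{Y,B}(E)\geq1$ for all $E$, then $|mH|$ defines a generically finite map for some $m\leq2^{C^n}$.
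\end{proposition}

\begin{proof}
Let $m$ be minimal, and assume that $m\geq2$. Apply Theorem~\ref{thm:fib} with $L=mH$, $\lambda=2/m$ and $R=1$. It suffices to rule out $m>\Omega^6$. In that case, put $b=\lceil m\Omega^{-6}\rceil$ and $m_i=2^{i-1}(b+3)$. Then
\begin{equation}\label{eq:mi}
3+m_1+\dots+m_n<m/\Omega.
\end{equation}
We construct a transcendence basis $x_1,\dots,x_q$ of $k_F$ with $x_i\in H^0(Y,m_iH)$.

Suppose that $x_1,\dots,x_i$ are given and $i<q$. On a resolution, let $S_l=\{x_l=c_l\}$ be very general fibers, and let $\Phi\supsetneq F$ be a component of their intersection. By Theorem~\ref{thm:fib}(2), there is a non-constant function on $\Phi$ which is a section of $\ddiv(\omega)+\lceil(b+2)H\rceil$. Applying Kawamata--Viehweg vanishing to one $S_l$ at a time, we lift it to a section $x_{i+1}$ of
\[\ddiv(\omega)+\lceil(b+2)H\rceil+\sum_{l\leq i}\pol(x_l).\]
Pushing forward to $Y$, we get $x_{i+1}\in H^0(Y,m_{i+1}H)$. It is not constant on $\Phi$, so it is independent of $x_1,\dots,x_i$. If it were not constant on $F$, its level sets would give $T(F)\geq m/m_{i+1}>\Omega$. So $x_{i+1}\in k_F$.

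If $q=n$, then $|m_nH|$ is generically finite, against the minimality of $m$. So $\dim F\geq1$. Apply Lemma~\ref{lem:adj} to $F$ and to
\[\Gamma=\Theta+\sum_i\big(\ddiv(x_i-c_i)+m_iH\big).\]
The resulting pair is not klt, because $\Theta$ is ample. It is crepant to $(F,B+(2\pm1+\sum m_i)H)$. This contradicts Theorem~\ref{thm:fib}(1) and~\eqref{eq:mi}.
\end{proof}

\subsection{Vertical divisors}

\begin{corollary}\label{cor:fano}
Let $X$ be a canonical Fano variety of dimension $n$. There is $m\leq2^{C^n}$ such that $|-mK_X|$ defines a generically finite map and $(-mK_X)^n\leq2^{C^n}$.
\end{corollary}

\begin{proof}
Write $K_X=\ddiv(\omega_X)$. Let $Y$ be the projective cone of the ring $\bigoplus_{i\geq0}\tau^iH^0(-iK_X)$, and let $H$ be the divisor at infinity. The form $\omega=\omega_X\wedge d\tau$ has divisor $-2H$.

We check that $Y$ is canonical. Let $w$ be a prime divisor over $Y$, with restriction $u$ to $X$, and put $\nu=w(\tau)+u(K_X)$. Then $w(H)=\max\{0,-\nu\}$ and
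\[a_Y(w)\geq a_X(u)+\nu+2w(H)\geq a_X(u).\]
If $u$ is non-trivial, then it is integer-valued, so $a_X(u)\geq1$. Otherwise, $w$ is a point of $\pp^1_{\cc(X)}$ and $a_Y(w)=1$.

By Proposition~\ref{prop:sections}, the ring has $n+1$ algebraically independent homogeneous elements of degree at most $2^{C^n}$. Let $m$ be the product of their degrees. Now apply Theorem~\ref{thm:fib} to $X$, with $B=0$, $L\in|-mK_X|$, $R=m$ and $\lambda=1/m>\Omega^{-6}$. On a resolution $\lceil-B\rceil$ is exceptional, so it has only constant sections. Hence $F=X$ by (2), and $L^n\leq\Omega$ by (1).
\end{proof}

\begin{theorem}\label{thm:vertical}
Let $(Y,B)$ be a projective sub-pair with $K_Y+B\sim_\qq0$. Let $k$ be algebraically closed in $\cc(Y)$. Assume that the generic fiber over $k$ has a crepant model which is a rationally connected klt pair of dimension $f$, with effective boundary. Let $0<\epsilon\leq1/2$, and let $u$ be a prime divisor of $k$ with $0<a(u)\leq\epsilon^{C^f}$. Then some prime divisor $E$ over $u$ has $a(E)\leq\epsilon$.
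\end{theorem}

\begin{proof}
We use induction on $f$. Take a $\qq$-factorial terminalization of the generic fiber, and run an MMP for its canonical divisor over $k$. The crepant boundary stays effective. We reach a Mori fiber space, whose base has function field $k'\supset k$. Its generic fiber $X$ is a terminal Fano variety of dimension $f'\geq1$.

Take $m$ as in Corollary~\ref{cor:fano}. General pencils in $|-mK_X|$ define a tower over $k'$, whose fibers have volume at most $2^{C^{f'}}$. On a resolution $\tilde X$, we have $\lceil-B\rceil\leq\lceil K_{\tilde X/X}\rceil$. So Lemma~\ref{lem:deg}, applied to $(X,0)$, bounds the degrees of the tower. By Proposition~\ref{prop:tower}, it suffices to find a prime divisor $u'$ of $k'$ over $u$ with
\[a(u')\leq\epsilon':=\epsilon^{C_0^{f'}},\]
where $C_0$ is absolute. If $k'=k$, we are done.

By~\cite[Theorem 3.3]{Amb05}, on a high smooth model $S$ of $k'$ the function $a$ is the log discrepancy of the discriminant sub-pair $(S,B_S)$, and the moduli part $-(K_S+B_S)$ is $\qq$-linearly equivalent to the pullback of a nef and big divisor. Thus the moduli part is a sum of a semiample divisor and an arbitrarily small multiple of a fixed effective divisor. Since $(S,B_S)$ is sub-klt over $\oo_u$, we can choose an effective $D\sim_\qq-(K_S+B_S)$ such that
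\[a/2\leq a_{S,B_S+D}\leq a\]
on all valuations centered over ${\rm Spec}\,\oo_u$. On the base of the Mori fiber space, which is rationally connected, the trace of $B_S+D$ is effective. Apply the inductive hypothesis to $(S,B_S+D)$ and $\epsilon'/2$. The constant $C=2C_0$ works.
\end{proof}

\subsection{A common complement}

\begin{proposition}\label{prop:gap}
Let $(X,\Delta+(1-\eta)S)$ be a projective klt log Calabi--Yau pair of dimension $n\geq1$. Assume that $\Delta$ has standard coefficients, and that $S$ is reduced, ample, and has no component in common with $\Delta$. Then $\eta\geq2^{-C^n}$.
\end{proposition}

\begin{proof}
We may assume that $\eta\leq1/2$. Let $\rho\colon Y\to X$ be the cyclic index one cover of the pair, with its eigenform $\omega$. The crepant sub-boundary on $Y$ is $-\ddiv(\omega)$. Its log discrepancies are positive integers, so $\omega$ is holomorphic on smooth models. As $\Delta$ is standard, we have $\ddiv(\omega)+\Theta=H$, where $H=\eta\rho^*S$ is a multiple of its support $\Theta$. By Proposition~\ref{prop:sections}, there are algebraically independent eigenfunctions $x_1,\dots,x_n\in H^0(mH)$ with $m\leq2^{C^n}$.

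If $f_i\in H^0(b_iH)$, then $df_1\wedge\dots\wedge df_n/\omega$ lies in $H^0((1+\sum b_i)H)$. Put
\[q=nm+1,\qquad J=dx_1\wedge\dots\wedge dx_n/\omega,\qquad\partial_i=x_i\,\partial/\partial x_i.\]
Then $J\in H^0(qH)$ is an eigenfunction, and $J\partial_i$ maps $H^0(bH)$ to $H^0((b+q)H)$. So the functions $c_i=\partial_iJ/J$ and $\partial_lc_i$ descend to $X$, and each is a ratio of sections of $4qH$.

On a general complete intersection curve, $-K_X$ has at least half the degree of $S$. By~\cite[Theorem 5]{MM86}, a very general point of $X$ therefore lies on a curve of $S$-degree at most $4n$. Suppose that $16nq\eta<1$. Then $c_i$ and $\partial_lc_i$ have degree less than one on this curve, so they are constant on it. On a component $\gamma$ of its preimage, we get
\[0=dc_i=\sum_l(\partial_lc_i)\,d\log x_l.\]
Some $x_l$ is non-constant on $\gamma$. Taking residues at one of its zeros, we find a non-zero $(\xi_l)\in\zz^n$ such that $\xi=\sum\xi_l\partial_l$ kills every $c_i$ along $\gamma$. As $\zz^n$ is countable and $\gamma$ passes through a very general point, $\xi c_i=0$ identically.

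Hence $\partial_i(\xi J/J)=0$ for all $i$, so $J$ is an eigenvector of $\xi$. The eigenvalues of $\xi$ define a non-trivial grading of $\cc[x_1,\dots,x_n,J]$ by a torsion-free group. So the fraction field of this ring is ruled. But $\omega$ is defined over this field, and it is holomorphic there because its pullback is. This is a contradiction, so $\eta\geq1/(16nq)$.
\end{proof}

\begin{theorem}\label{thm:gap}
There is an integer $2\leq m_n\leq2^{C^n}$ with the following property. Let $X$ be a Fano type variety of dimension at most $n$. Let $\Delta$ have standard coefficients, and let $B$ be a klt complement of $(X,\Delta)$. Then $(X,\Delta)$ has a complement $B^+$ such that every prime divisor $E$ over $X$ with $a_{X,B}(E)\leq1/m_n$ is a log canonical place of $(X,B^+)$.
\end{theorem}

\begin{proof}
Choose the $m_n$ increasing, with $1/m_n$ below the bound of Proposition~\ref{prop:gap}. We use induction on $n$. Put $c_0=1-1/m_n$.

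\emph{Step 1: One divisor.}
Let $X$ be $\qq$-factorial, and let $S$ be a prime divisor not in $\Delta$. Assume that $(X,\Delta+c_0S)$ has a klt complement. We show that $(X,\Delta+S)$ has a complement. Replace $X$ by the output of a $-(K_X+\Delta+S)$-MMP. The hypothesis is preserved.

We claim that $(X,\Delta+S)$ is lc. Otherwise, the log canonical threshold $c$ of $S$ lies in $(c_0,1)$. By tie-breaking, as in the proof of~\cite[Lemma 1]{Xu14}, some log canonical place of $(X,\Delta+cS)$ is a Koll\'ar component of $(X,\Delta+c_0S)$ over the generic point of its center. Let $F$ be its general fiber over the center, and let $\Delta_F(b)$ be the different of $\Delta+bS$ on $F$. Then $1\leq\dim F<n$, the pair $(F,\Delta_F(c_0))$ is klt log Fano, and $K_F+\Delta_F(c)\equiv0$.

All coefficients of $\Delta+c_0S$ are at least $1/2$. By the formula for the different, each coefficient of $\Delta_F(b)$ is either standard and independent of $b$, or of the form $1-(1-b)/l$ with $l\in\zz_{>0}$. The second kind occurs, since $\Delta_F(c)\neq\Delta_F(c_0)$. By induction, the part of the first kind has a complement with coefficient one along all components of the second kind. This complement is at least $\Delta_F(c)$ and different from it, which contradicts $K_F+\Delta_F(c)\equiv0$. The claim follows.

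Suppose that the MMP ended with a Mori fiber space. On a general fiber, $S$ is then ample, and $\Delta+(1-\eta)S$ is a klt Calabi--Yau boundary for some $0<\eta\leq1/m_n$. This contradicts Proposition~\ref{prop:gap}. So $-(K_X+\Delta+S)$ is semiample, and a complement exists.

\emph{Step 2: All divisors.}
There are finitely many divisors $S_1,\dots,S_q$ with $a_{X,B}(S_i)\leq1/m_n$. Extract them on a $\qq$-factorial model, which is again of Fano type, and remove them from $\Delta$. Then $\Delta+c_0\sum S_i$ has a klt complement.

Fix an integer $l\geq m_n$. By Step 1 and a convex combination with the klt complement, we can raise the coefficient of one $S_i$ to $1-1/l$ and still have a klt complement. The coefficients remain standard, so we can do this for each $S_i$ in turn. Letting $l\to\infty$, we see that $-(K_X+\Delta+\sum S_i)$ is pseudo-effective, and that the pair is lc on the minimal model of this divisor. There the divisor is semiample. So $(X,\Delta+\sum S_i)$ has a complement, and we push it down.
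\end{proof}

\section{Toroidalization of finite actions}

In this section, we prove Theorem~\ref{thm:main} and the upper bound in Corollary~\ref{cor:pi1}. For a prime divisor $E$, we write $I_E$ for its inertia group. The image of $E$ over the quotient pair has log discrepancy $a(E)/|I_E|$.

\begin{proposition}\label{prop:twist}
Let a finite group $G$ act faithfully on a rationally connected klt log Calabi--Yau pair $(S,B_S)$ of dimension $n$. Let $m\geq2$ be an integer. For every $g\in G$, there is $1\leq e\leq m^{C^n}$ such that either $g^e=1$, or $g^e\in I_E$ for a prime divisor $E$ over $S$ with $a(E)/|I_E|\leq1/m$.
\end{proposition}

\begin{proof}
Let $o$ be the order of $g$, and let $K=\cc(S)$. Let $g$ act on a new variable by $\tau\mapsto\zeta\tau$, where $\zeta$ is a primitive $o$-th root of unity, and put $t=\tau^o$. Consider the quotient by $g$ of
\[(S,B_S)\times(\pp^1,\{0\}+\{\infty\}).\]
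It is an lc log Calabi--Yau pair. Its generic fiber over $\cc(t)$ is a form of $(S,B_S)$, and $a(\ord_t)=0$.

Put $\epsilon'=m^{-C^n}$, and subtract $\epsilon'\ddiv(t)$ from the boundary. By Theorem~\ref{thm:vertical}, there is a prime divisor $E'$ over $t=0$ with
\[a(E')+\epsilon'e\leq1/m,\qquad\text{where }e=\ord_{E'}(t).\]
In particular $e\leq m^{C^n}$. Assume that $g^e\neq1$.

Extend $\ord_{E'}$ to a valuation of $K(\tau)$, and let $w$ be its restriction to $K$. It is integer-valued on $K^g$. Choose a non-zero $y\in K$ with $gy=\zeta y$. As $y/\tau$ is invariant, $w(y)\equiv e/o$ modulo $\zz$. So $w$ is non-trivial, say $w=b\ord_E$. Its ramification index over $K^g$ is a multiple of the order of $e/o$ in $\qq/\zz$, which is the order of $g^e$. Hence $g^e\in I_E$. Finally, $b|I_E|\geq1$ because $w$ is integer-valued on $K^G$, and $b\,a(E)\leq a(E')\leq1/m$.
\end{proof}

Let $G$ act on an lc germ $(X,B;x)$ for which $x$ is an lc center. Take an equivariant log resolution $\tilde X$. By a \emph{stratum} we mean a stratum of the coefficient one part of its crepant sub-boundary. For a minimal stratum $W$ over $x$, let $I_W$ be the group of elements which fix $W$ pointwise and preserve each coefficient one component containing it. This group acts faithfully and diagonally on the normal space, so it is abelian. The next lemma is a form of the argument in~\cite[Section 4]{Mor21}.

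\begin{lemma}\label{lem:link}
The group $I_W$ does not depend on $W$. In particular, it is normal in $G$.
\end{lemma}

\begin{proof}
An equivariant MMP gives a dlt model with the same strata, isomorphic to $\tilde X$ at their generic points. By~\cite[Theorem 4.40]{Kol13}, any two minimal strata over $x$ are joined by a chain of $\pp^1$-links. So it suffices to compare $W_1$ and $W_2$ when they are disjoint divisors on a projective stratum $P$, and are the only lc centers of the induced plt Calabi--Yau pair on $P$.

An element $g\in I_{W_1}$ preserves $P$. Hence it preserves $W_2$ and each component containing $W_2$. After an equivariant small modification, run a $g$-equivariant $(-W_1)$-MMP on $P$. As in the proof of~\cite[Proposition 4.37]{Kol13}, the two divisors are not contracted and stay disjoint. So the MMP ends with a conic bundle for which both are birational sections. Since $g$ is trivial on $W_1$, it is trivial on the base, and thus on $W_2$. We conclude by symmetry.
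\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Step 1: The boundary.}
The quotient of $(X,\Delta;x)$ by $G$ is klt with standard coefficients. Let $S'$ be a Koll\'ar component over it~\cite{Xu14}. By the connectedness theorem, its preimage is a $G$-invariant Koll\'ar component $S$ over $x$. The pair $(S',\Delta_{S'})$ given by adjunction is klt log Fano with standard coefficients. It is the quotient of the corresponding pair on $S$ by the image $\bar G$ of $G$. The variety $S$ is rationally connected~\cite{Zha06}.

Choose a klt complement $B_{S'}$ of $(S',\Delta_{S'})$, and let $B^+$ be given by Theorem~\ref{thm:gap}. By Serre vanishing, $B^+-\Delta_{S'}$ extends to an effective anti-log canonical $\qq$-divisor on the plt blow-up of $X/G$. The resulting pair is lc near $S'$ by inversion of adjunction~\cite{Kaw07}. Push it down to $X/G$ and pull it back to $X$. We obtain a $G$-invariant lc boundary $B\geq\Delta$, of which $S$ is a log canonical place.

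\emph{Step 2: The orders of elements.}
Apply Proposition~\ref{prop:twist} to $\bar G$, to the pullback of $B_{S'}$, and to $m=m_n$. For each $g\in G$, we get $e\leq Q:=m_n^{C^n}$ such that $g^e$ acts trivially either on $S$, or on a divisor $E$ over $S$ whose image is a log canonical place of $(S',B^+)$.

Choose an equivariant log resolution $\tilde X$ of $(X,B)$ on which $S$ is a divisor, and on which each of these finitely many $E$ is a divisor of $S$. Then each $E$ is a stratum of codimension two. Let $A\triangleleft G$ be the group of Lemma~\ref{lem:link}.

In both cases, $g^e$ fixes pointwise a stratum $V\subset S$ and preserves the components containing $V$. Let $W\subset V$ be a minimal stratum. Every other component through $W$ is determined by its trace on $V$, so it is preserved as well. Thus $g^e\in I_W=A$. The same argument shows that $A$ contains the kernel of $G\to\bar G$.

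\emph{Step 3: The index.}
The group $G/A$ acts faithfully on the rationally connected variety $S/A$, and its elements have order at most $Q\leq2^{C^n}$. By Lemma~\ref{lem:groups}, we have $[G:A]\leq2^{2^{Cn}}$ after enlarging $C$.

\emph{Step 4: The model.}
Let $r$ be the rank of $A$. If $r=0$, take $Y=Z=X$. Otherwise, let $W\subset S$ be a minimal stratum, of codimension $q\leq n$ in $\tilde X$. Local equations of the components through $W$ can be chosen to be $A$-eigenfunctions. This embeds $A$ in $\mathbb G_m^q$.

Write generators of $A$ as $\exp(2\pi i\alpha_l)$, with $\alpha_1,\dots,\alpha_r\in\qq_{>0}^q$. The subtorus given by the span of the $\alpha_l$ contains $A$, so these vectors are linearly independent. Choose a regular projective subdivision of the orthant in which their cone is a union of cones. Pick an $r$-dimensional cone $\sigma$ in this union.

The subdivision gives an $A$-equivariant log resolution $Y_1\to\tilde X$, toroidal over the generic point of $W$. The rays of $\sigma$ give $A$-invariant log canonical places $E_1,\dots,E_r$ with center $x$, and $\sigma$ gives a component $Z$ of their intersection. The field $\cc(Z)$ is generated over $\cc(W)$ by the monomials in $\sigma^\perp$. These are $A$-invariant, so $A$ fixes $Z$ pointwise. With an invariant coefficient field and eigenfunctions as equations of the $E_i$, we see that (2) and (3) hold on $Y_1$.

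For small $\eta>0$, the pair $(X,(1-\eta)B+\eta\Delta)$ is klt, and its crepant sub-boundary $B_1$ on $Y_1$ has positive coefficient along each $E_i$. Choose an $A$-invariant effective divisor $F$, supported on exactly the other exceptional divisors, such that $(Y_1,B_1+F)$ is a klt pair with effective boundary. An $A$-equivariant MMP for this pair over $X$ contracts exactly the components of $F$, and it is an isomorphism outside $F$. Since $Y_1$ is a log resolution, $F$ does not contain $Z$. The output $Y$ satisfies (1)--(3).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pi1}]
The group is finite by~\cite{Bra21}. Apply Theorem~\ref{thm:main} to its action on the universal cover of an \'etale neighborhood. The quotient of the resulting lc pair has a dual complex of dimension at least $r-1$, so $r\leq\rho+1$. The lower bound is given by Example~\ref{ex:lower}.
\end{proof}

\section{Examples and Questions}

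In this section, we prove the lower bound in Theorem~\ref{thm:growth}. The upper bound is Theorem~\ref{thm:main}.

\begin{example}\label{ex:lower}
Let $s_1=2$ and $s_{i+1}=s_i(s_i-1)+1$. For $n\geq2$, put $q=s_n-1$ and $b=2q-1$. Then $\sum_{i<n}1/s_i=1-1/q$ and $b\geq q\geq2^{2^{n-2}}$. Consider
\[X=\{x_1^{s_1}+\dots+x_{n-1}^{s_{n-1}}+y^b+z^b=0\}\subset\mathbb A^{n+1},\]
with the diagonal action of $G=\mu_{s_1}\times\dots\times\mu_{s_{n-1}}\times\mu_b^2$. The quotient pair is $(\mathbb A^n,\Delta')$. Here $\Delta'$ is supported on $n+1$ general hyperplanes through the origin, with standard coefficients at most $1-1/b$. The exceptional divisor $E\simeq\pp^{n-1}$ of the blow-up of the origin has log discrepancy
\[\frac2b-\frac1q=\frac1{bq}.\]

Let $D\geq0$ have multiplicity at most $1/(bq)$ at the origin. This is necessary for $\Delta'+D$ to be lc. The boundary induced on $E$ is at most
\[\Big(1-\frac1b\Big)\sum H_i+\frac1b\,(bD_E),\]
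where the $H_i$ are the traces of the hyperplanes and $D_E$ is the tangent cone of $D$. The divisor $\sum H_i$ has normal crossings, and $bD_E$ has degree at most $1/q<1$. So this boundary is klt. By inversion of adjunction, $E$ is the only possible log canonical place of $(\mathbb A^n,\Delta'+D)$ near the origin. Taking $D=0$, we also see that $X$ is klt.

Thus a $G$-invariant lc boundary on $(X;0)$ has only finitely many log canonical places. Two places meeting in a toroidal stratum would produce infinitely many. So in any toroidalization we have $r\leq1$, and $A$ is cyclic. Since $G$ contains $\mu_b^2$, we get
\[c(n)\geq b\geq2^{2^{n-2}}.\]
Likewise, $(\mathbb A^n,\Delta';0)$ has regularity zero, and its regional fundamental group surjects onto $G$. So every cyclic subgroup of this fundamental group has index at least $b$.
\end{example}

Our argument gives $\log c(n)\leq C^n$ with a large $C$, while the example gives growth of order $2^n$.

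\begin{question}
Is $\log c(n)=O(2^n)$?
\end{question}

\end{document}
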